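\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref,enumerate}

\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\mrk}{mrk}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\cl}{cl}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Pui}{\mathcal{P}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\subs}{\subseteq}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}[prop]{Corollary}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{fact}[prop]{Fact}

\title[The Tate uniformization]{Existential closedness, quasiminimality and
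superstability for the Tate uniformization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{03C65, 03C45, 11G07, 11J91}
\keywords{Tate curve, quasiminimality, Schanuel property, predimension}

\begin{document}

\begin{abstract}
Let $K$ be $\C$ or $\C_p$, and let $u:K^\times\to E(K)$ be the Tate
uniformization with parameter $q$. We prove the analogue for $u$ of Zilber's
exponential-algebraic closedness conjecture, and deduce that $(K;+,\cdot,u)$ is
quasiminimal. For all but countably many complex $q$ we also prove a uniform
analogue of Schanuel's conjecture, axiomatize the first-order theory, and show
that it is superstable. All the results are unconditional.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The Tate uniformization}

Let $K$ be $\C$ or $\C_p$, and let $q\in K$ with $0<|q|<1$. The Tate curve
$E=E_q$ comes with a surjective analytic homomorphism $u:K^\times\to E(K)$ whose
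kernel is $q^\Z$, and $u^*\omega=dx/x$ for an invariant differential $\omega$ on
$E$ \cite[Chapter~V]{Sil}. The first coordinate of $u$ is the classical
multiplicatively periodic function
\[ X_q(x)=\sum_{k\in\Z}\frac{q^kx}{(1-q^kx)^2}-2\sum_{k\ge1}\frac{kq^k}{1-q^k}.\]
We write $K_q$ for the field $K$ expanded by the graph $\Gamma$ of $u$, which is
a subgroup of $G=\gm\times E$.

Zilber's programme for complex exponentiation \cite{Z05} predicts three things:
a Schanuel inequality, the solvability of every system of equations which is not
overdetermined, and \emph{quasiminimality}, meaning that each definable subset of
the field is countable or co-countable. All three are open for $\exp$. Bays and
Kirby \cite{BK} extended the programme to analytic correspondences between
semiabelian varieties, of which $\Gamma$ is an example, and reduced
quasiminimality to solvability.

The group $\Gamma^n$ is the exponential of a linear subspace of the Lie algebra
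of $G^n$. Gallinaro solved the problem of intersecting such subgroups with
subvarieties in tori \cite{GalT} and in abelian varieties \cite{GalA}, and
Gallinaro and Kirby \cite{GK} proved that complex powers are quasiminimal. The
argument for tori degenerates a subvariety to a coset, and the argument for
abelian varieties uses compactness. Neither is available in $G^n$. Over $\C_p$,
Eterovi\'c and Vermeulen \cite{EV} proved quasiminimality for a blurred version
of $u$, in which $\Gamma$ is replaced by a larger group. Here we treat $u$
itself, over both fields.

\subsection{Existential closedness and quasiminimality}

For $(x,P)\in G^n$ and $m\in\Z^n$ put $x^m=\prod x_i^{m_i}$ and
$mP=\sum m_iP_i$. For a subspace $M\subs\Q^n$, let $x^M$ and $MP$ be the sets of
these elements for $m\in M\cap\Z^n$. Let $V\subs G^n$ be an irreducible variety
over an algebraically closed field $k$, with generic point $(x,P)$. We call $V$
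\emph{rotund} if $\td(x^M,MP/k)\ge\dim M$ for every $M$, and \emph{free} if
$x^m\notin k$ for every $m\ne0$. Freeness imposes no condition on $P$.

\begin{theorem}\label{EC}
Let $V\subs G^n$ be an irreducible, rotund, free variety of dimension $n$ over
$K$. Then $V\cap\Gamma^n$ is Zariski dense in $V$.
\end{theorem}

Freeness cannot be dropped, since $\{a\}\times E$ meets $\Gamma$ only once.

\begin{theorem}\label{QM}
For every $q$, over $\C$ or $\C_p$, the structure $K_q$ is quasiminimal.
\end{theorem}

\subsection{The first-order theory}\label{axioms}

Now take $K=\C$, and suppose that $j=j(E)$ is not $0$ or $1728$. Identify $E$
with a Weierstrass curve over $\Q(j)$. This does not change the sets which are
definable with parameters. Add constants for $k_0=\Q(q,j)^\alg$, and let
$\gen{q}$ be the group of all roots of powers of $q$. Consider the following
axioms for a structure $(F;+,\cdot,u)$, in which $\Gamma$ again denotes the graph
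of $u$.
\begin{description}
\item[1. Homomorphism] $F$ is an algebraically closed extension of $k_0$, and
$u:F^\times\to E(F)$ is a homomorphism which agrees with the complex one on
$\gen q$.
\item[2. Uniform Schanuel property] For each $V\subs G^n$ over $k_0$ with
$\dim V<n$, there are finitely many pairs $(m,a)\in\Z^n\times\Z$ with $m\neq0$
such that every $(x,u(x))\in V$ satisfies $x^m=q^a$ for one of them.
\item[3. Existential closedness] If $V\subs G^n$ is irreducible, rotund, free and
of dimension $n$ over $F$, then $V\cap\Gamma^n$ is Zariski dense in $V$.
\end{description}

\begin{theorem}\label{FO}
For all but countably many $q$, the structure $\C_q$ satisfies axioms 1--3. For
these $q$, the models of the axioms are exactly the models of the complete theory
of $\C_q$, and that theory is superstable.
\end{theorem}

Stable expansions of $\C$ by a transcendental function were known from the
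specially constructed Liouville functions of Wilkie and Koiran \cite{Wil,Koi}.
Zilber's theory of raising to powers \cite{Z03} is superstable, but concerns
multivalued functions. We know of no earlier example given by a classical
single-valued function.

\subsection{Working over the kernel}

The model-theoretic method is that of Kirby and Zilber \cite{KZ}. They pass to a
saturated model, confine the failure of the Schanuel inequality to the kernel,
and run a back-and-forth argument over the kernel. Saturation supplies the
systems of division points that are needed, and upgrades solutions to generic
solutions. The price is that the inequality has to survive in elementary
extensions. For $\exp$ they show that this is equivalent to the conjecture on
intersections with tori.

For $u$ we secure the inequality in two ways. For arbitrary $q$ we enlarge the
kernel to a countable subfield which absorbs every possible counterexample, and
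this leads to Theorem~\ref{QM}. For general $q$ we let $q$ vary, and show that
there are no counterexamples even in elementary extensions. This leads to
Theorem~\ref{FO}. The main new ingredient is the proof of Theorem~\ref{EC}.

\subsection{Outline of the paper}

Section~\ref{schanuel} proves the two Schanuel properties. Section~\ref{algebra}
puts the function field of a rotund variety into triangular form, and
section~\ref{closedness} uses that form to prove Theorem~\ref{EC}.
Section~\ref{theory} contains the back-and-forth argument and the proofs of
Theorems~\ref{QM} and~\ref{FO}. Section~\ref{comments} gives some corollaries and
says what is left open.

\section{The Schanuel property and the kernel}\label{schanuel}

\subsection{The predimension}

Let $F$ be an algebraically closed field of characteristic zero, let $E$ be
defined over a countable algebraically closed subfield $k_0$, and let
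$u:F^\times\to E(F)$ be a homomorphism. A \emph{subspace} is a subgroup of
$F^\times$ containing all roots of its elements. We write $\gen{A,x}$ for the
subspace generated by $A$ and $x$, and $\mrk(x/A)$ for its rank over $A$. For a
subspace $A$ and a finite tuple $x$ from $F^\times$, put
\[ k_A=k_0(A,u(A))^\alg,\qquad \delta(x/A)=\td(x,u(x)/k_A)-\mrk(x/A).\]
This depends only on $D=\gen{A,x}$, and we also write $\delta(D/A)$. It is
additive in towers. If $D$ has finite rank over $D\cap A$, then
\begin{equation}\label{submod}
\delta(\gen{A,D}/A)\le\delta(D/D\cap A),
\end{equation}
because the two ranks agree and transcendence degree can only drop.

We call $A$ \emph{strong} if $\delta(x/A)\ge0$ for all $x$. In that case, if $x$
and $u(x)$ are both defined over $k_A$ then $x\in A$. For strong $A$ put
$d(x/A)=\min_y\delta(x,y/A)$. If $y$ attains the minimum then $\gen{A,x,y}$ is
strong. For a single element, $d$ is $0$ or $1$. Unions of chains of strong
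subspaces are strong.

\subsection{Ax's theorem}

Fix any nonzero invariant differential $\omega$ on $E$. For a point $(x,P)$ of
$G^n$ over a field, consider the K\"ahler differentials
\[\alpha_i=\frac{dx_i}{x_i}-P_i^*\omega\qquad(i=1,\dots,n).\]
The next lemma is a case of Ax's theorem \cite{Ax71,Ax72}. We recall his
argument.

\begin{lemma}\label{ax}
Let $\D$ be a set of derivations of a field $F$ of characteristic zero. Suppose
that their common constants form an algebraically closed field $C$, over which
$E$ and $\omega$ are defined. Let $(x,P)\in G^n(F)$, with $x$ multiplicatively
independent modulo $C^\times$, and suppose that each $\alpha_i$ vanishes on $\D$.
Then for every subfield $R\supseteq C(x,P)$ we have
\[\td(R/C)\ge n+\rk(\D|_R),\]
where $\rk$ denotes the dimension of the $F$-linear span.
\end{lemma}
\begin{proof}
The $\alpha_i$ lie in the annihilator of $\D|_R$ in $\Omega_{R/C}\otimes F$, so
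it suffices to prove that they are $F$-linearly independent. Otherwise, take a
shortest relation $\sum c_i\alpha_i=0$ with some coefficient equal to $1$. The
$\alpha_i$ are closed and vanish on $\D$, so their Lie derivatives along $\D$ are
zero. Differentiating the relation shows that all the $c_i$ lie in $C$.

On a normal projective model of $C(x,P)$, the forms $P_i^*\omega$ are regular
along every prime divisor $Z$. Taking residues gives $\sum c_i\ord_Z(x_i)=0$ for
all $Z$. So the integer vectors $(\ord_Zx_i)_i$ do not span $\Q^n$. Hence some
$x^m$ with $m\neq0$ has no zeros or poles, and lies in $C$, a contradiction.
\end{proof}

\begin{cor}\label{jacobian}
An irreducible variety $V\subs G^n$ of dimension $n$ over $k$ is rotund if and
only if $\alpha_1,\dots,\alpha_n$ is a basis of $\Omega_{k(V)/k}$.
\end{cor}
\begin{proof}
If the $\alpha_i$ are independent, then the forms $\sum m_i\alpha_i$ for $m\in M$
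witness that $\td(x^M,MP/k)\ge\dim M$. If they are dependent, there is a nonzero
$k$-derivation of $k(V)^\alg$ on which they all vanish. Let $C$ be its field of
constants, and let $M$ be spanned by the $m$ with $x^m\in C$. Then $MP\subs E(C)$
too. Lemma~\ref{ax} gives $\td(x,P/C)\ge n-\dim M+1$, so
$\td(x^M,MP/k)<\dim M$.
\end{proof}

The residue argument also shows that $V$ is free if and only if the $dx_i/x_i$
are linearly independent over $k$. Hence rotundity and freeness are definable in
families of irreducible varieties of dimension $n$, and axiom~3 is a first-order
scheme.

\subsection{Enlarging the kernel}

In this subsection $u^*\omega=dx/x$, and $k_0\subs K$ is a countable
algebraically closed field over which $E$ and $\omega$ are defined. Call a
$k_0$-derivation \emph{compatible} if it is annihilated by
$\alpha(x)=dx/x-u(x)^*\omega$ for every $x\neq0$. If $C$ is the constant field of
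a set of compatible derivations, then $x\in C$ if and only if $u(x)\in E(C)$.
Lemma~\ref{ax} gives
\begin{equation}\label{plusone}
\delta(x/C^\times)\ge1\quad\text{for every tuple $x$ not contained in $C$.}
\end{equation}
The use of these constant fields as a closure operator follows \cite{Kir,BK}.

\begin{prop}\label{kernel}
Let $X\subs K$ be finite. There is a countable subfield $C\supseteq X$ of $K$
with the following property. If $(F,C^*)$ is a non-principal ultrapower of
$(K_q,C)$ over $\N$, then $C^*$ is the constant field of a set $\D$ of compatible
derivations of $F$, and every finite tuple from $F$ is killed by some nonzero
member of $\D$.
\end{prop}
\begin{proof}
For countable $X$, let $\cl(X)$ be the constant field of all the compatible
derivations which kill $X$. We claim that it is countable. Put $k=k_0(X)^\alg$.
By linear duality, $a\in\cl(X)$ if and only if $da$ lies in the span of finitely
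many $\alpha(x_i)$ in $\Omega_{K/k}$.

Let $W$ be the locus of $(a,x,u(x))$ over $k$. On a smooth dense open subset
$W^\circ$, defined over $k$, we have $da=\sum f_i\alpha_i$ with the $f_i$
regular. So the coordinate $a$ is constant along every analytic arc in
$W^\circ\cap(K\times\Gamma^n)$. By curve selection it is locally constant on this
analytic set. Since $K$ is second countable, it takes only countably many values
there. There are countably many $W$, which proves the claim.

Take $C=\cl(X)$, and let $\D$ consist of the ultraproducts of compatible
derivations which kill $C$. Its constant field is $C^*$. The last assertion holds
because $\cl(C\cup a)\ne K$ for every finite tuple $a$ from $K$.
\end{proof}

\subsection{The uniform Schanuel property}

Let $K=\C$ and put $e(w)=e^{2\pi iw}$. Let $\Delta$ be a small disc in the upper
half-plane on whose closure $j(\tau)\ne0,1728$. Let $U(\tau,z)$ be the image of
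$e(z)$ under the uniformization with $q=e(\tau)$, in a fixed Weierstrass model
over $\Q(j)$. There are two choices of sign, and each gives a holomorphic map
near $\overline\Delta\times\C$. We use the following case of the mixed
Ax--Schanuel theorem of Gao and Klingler \cite[Theorem~1.1]{GaoK}, proved also by
Chiu \cite{Chiu}.

\begin{fact}\label{mixed}
Let $\tau,z_1,\dots,z_n,w_1,\dots,w_h$ be holomorphic germs in one variable, with
$\tau$ non-constant and taking values in $\Delta$. Suppose that $1,\tau,z$ are
$\Q$-linearly independent, and that $w$ is $\Q$-linearly independent modulo
constants. Then
\[\td\big(\tau,z,w,j(\tau),U(\tau,z),e(w)\,/\,\C\big)\ge n+h+2.\]
\end{fact}

The general theorem bounds this transcendence degree below by $1$ plus the
dimension of the weakly special closure of the arc. Here the ambient space is the
product of $\gm^h$ with the $n$-th fibre power of the universal elliptic curve.
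The hypotheses say that the arc is weakly Hodge generic in each factor. The
algebraic monodromy group $\mathrm{SL}_2\ltimes\mathbb{G}_\mathrm{a}^{2n}$ of the
elliptic factor is perfect, and that of $\gm^h$ is abelian. So the weakly special
closure is the whole product, of dimension $n+h+1$.

The next proof combines the use of a generic parameter, as in \cite{BKW}, with
the cell decomposition argument of \cite{KZ06}.

\begin{prop}\label{USP}
For all but countably many $q$, the structure $\C_q$ satisfies axiom~2.
\end{prop}
\begin{proof}
It is enough to treat one disc $\Delta$ and one sign. Let $\mathcal V$ be a
variety over $\Q$, of dimension less than $l+n+2$, in the space of tuples
$(q,j,\kappa,x,P)$ with $\kappa\in\gm^l$, $x\in\gm^n$, and $P$ in the $n$-th
power of the curve with invariant $j$. For $k\in\Z^l$ and $k'\in\Z^n$, the
condition
\[\big(e(\tau),\,j(\tau),\,e(k\tau),\,e(z+k'\tau),\,U(\tau,z)\big)\in\mathcal V\]
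defines an analytic subset of $\Delta\times\C^n$, with countably many irreducible
components. Discard the value of $\tau$ on each component where $\tau$ is
constant, for all $\mathcal V,k,k'$. This discards countably many values.

Fix $\mathcal V$, and a bounded open set $B\subs\C^n$ which contains a
fundamental domain for $(\Z+\Z\tau)^n$ for every $\tau\in\Delta$. For a parameter
\[\theta=(\tau_0,z_0,k,k',c,c')\in
\Delta\times B\times\R^l\times\R^n\times(\C^\times)^l\times(\C^\times)^n\]
consider the germ at $(\tau_0,z_0)$ of the map
\[\psi_\theta(\tau,z)=\big(e(\tau),\,j(\tau),\,c\,e(k(\tau-\tau_0)),\,
c'e(z+k'(\tau-\tau_0)),\,U(\tau,z)\big).\]
Let $\Theta$ be the set of $\theta$ for which $(\tau_0,z_0)$ is a limit of points
of $\psi_\theta^{-1}(\mathcal V)$ with $\tau\ne\tau_0$. We may restrict to
$|k(\tau-\tau_0)|\le1$ and $|k'(\tau-\tau_0)|\le1$, so $\Theta$ is definable in
$\R_{\mathrm{an}}$.

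We claim that for $\theta\in\Theta$, one of the tuples $(1,\tau_0,z_0)$ and
$(1,k)$ is $\Q$-linearly dependent. Suppose not, and choose an arc through
$(\tau_0,z_0)$ in $\psi_\theta^{-1}(\mathcal V)$ on which $\tau$ is non-constant.
Extend $\tau,k_1\tau,\dots,k_l\tau$ to a basis $w$, modulo constants, of the
$\Q$-span of these functions and the $z_i+k_i'\tau$. If $w$ has length $h$, then
$\td(\tau,z,w/\C)\le h-l$. Fact~\ref{mixed} now gives
$\td(j(\tau),U(\tau,z),e(w)/\C)\ge n+l+2$. All these functions are algebraic over
the coordinates of $\psi_\theta$, which contradicts the bound on
$\dim\mathcal V$.

The set $\Theta$ is a finite union of connected analytic cells \cite{vdDM}. By
the Baire category theorem and analytic continuation, a single linear relation
holds on each cell. So finitely many relations suffice.

Now let $q=e(\tau_0)$, where $\tau_0$ was not discarded. A point
$(q,j,\kappa,x,u(x))\in\mathcal V$ with $\kappa\in(\ker u)^l$ gives an element of
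$\Theta$, by writing $\kappa=e(k\tau_0)$ and $x=e(z_0+k'\tau_0)$ with $k,k'$
integral and $z_0\in B$. Hence the point satisfies one of finitely many relations
$m\,u(x)=0$ or $\kappa^m=q^a$, with $m\neq0$. This is a first-order statement, so
it holds in every elementary extension $F$ of $\C_q$.

Let $y$ be a tuple from $F^\times$ which is multiplicatively independent over
$\gen q$. Replacing $y$ by independent monomials in it, we may assume that
$y=(\kappa,x)$, with $\kappa$ in the kernel and $u(x)$ linearly independent over
$\Z$. If $\delta(y/\gen q)<0$, then the locus of $(q,j,\kappa,x,u(x))$ over $\Q$
is a variety $\mathcal V$ as above, which is impossible. So $\gen q$ is strong in
every elementary extension of $\C_q$. By compactness, axiom~2 follows.
\end{proof}

\section{Some algebra of rotund varieties}\label{algebra}

Fix $V$ as in Theorem~\ref{EC}, with generic point $(x,P)$ over $K$. We would
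like to solve the equations $u(x)=P$ by sending some monomials in $x$ to zero or
infinity, and imposing the remaining equations one at a time. The difficulty is
that $x$ and $P$ depend on each other, so the order matters. This section finds a
suitable order. Changes of coordinates by $\mathrm{GL}_n(\Z)$ preserve
$\Gamma^n$, rotundity and freeness, and we make them freely.

\subsection{Residues}

The following lemma plays the role of the tropical degenerations in \cite{GalT}.
Groups $\Z^d$ and $\Q^d$ are always ordered lexicographically.

\begin{lemma}\label{residue}
Let $L$ be a field isomorphic to $\C$, and let $\xi$ be an $s$-tuple of nonzero
elements of an extension field, with $\td(\xi/L)=d$. Let $T\subs L^s$ be a
subspace such that $t\mapsto\sum t_i\,d\xi_i/\xi_i$ sends a basis of $T$ to a
basis of $\Omega_{L(\xi)/L}$. Then there is a valuation
$\nu:L(\xi)^\times\to\Z^d$, trivial on $L$, such that the kernel $U\subs\Q^s$ of
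$m\mapsto\nu(\xi^m)$ satisfies $L^s=T\oplus(U\otimes L)$.
\end{lemma}
\begin{proof}
We may take $L=\C$ and $d>0$. Let $X$ be a smooth dense open subset of the locus
of $\xi$, and choose a smooth compactification with simple normal crossings
boundary. The wedge product of the given basis is a nonzero logarithmic $d$-form
$\eta$.

We use three results of Deligne \cite[\S\S2.3, 3.2]{Del}. Global logarithmic
forms inject into cohomology. Pull-back maps are strict for the weight
filtration. Finally, $\mathrm{Gr}^W_{2d}H^d(X)$ is detected by the iterated
residues at the points where $d$ boundary components meet.

The class of $\eta$ is nonzero, and is pulled back from $H^d(\gm^s)$, which is
pure of weight $2d$. So $\eta$ has a nonzero residue at some point of an
intersection $Z_1\cap\dots\cap Z_d$ of boundary components. Up to a nonzero
factor, this residue is the determinant of the map $T\to\C^d$ given by
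$t\mapsto(\sum_it_i\ord_{Z_a}\xi_i)_a$. Take for $\nu$ the lexicographic
valuation at that point, in local equations of the $Z_a$.
\end{proof}

\subsection{The graded variety}

A \emph{chain} is an increasing sequence $N=(N_k)_{k\ge1}$ of subspaces of $\Q^n$
which is eventually equal to $\Q^n$. Put $N_0=N_{-1}=0$, and
\[F_k=K(x^{N_k},N_{k-1}P)^\alg,\qquad
\Psi(N)=\sum_{k\ge1}\big(\td(F_k/K)-\dim N_{k-1}\big).\]
By rotundity each term is non-negative, and almost all are zero because
$\dim V=n$. Fix a chain for which $\Psi$ is minimal. This choice is suggested by
the min--max formulas for degrees of determinants in \cite{Mur,Hir}.

Say $N_r=\Q^n$. Choose coordinates so that $N_k=H_1\oplus\dots\oplus H_k$, where
$H_k$ is spanned by the $k$-th block of coordinate vectors. Blocks may be empty,
and we put $H_0=H_{r+1}=0$. For $1\le k\le r+1$, consider the $x_i$ in block $k$
together with the $P_i$ in block $k-1$. This tuple generates $F_k$ over $F_{k-1}$
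up to algebraic closure. Let $Y_k$ be its locus over $F_{k-1}$.

Extending scalars to $K'=F_{r+1}$, we obtain an irreducible variety
\[Y=Y_1\times\dots\times Y_{r+1}\subs G^n\]
of dimension $n$. Write its generic point over $K'$ as
$y=(y_1,\dots,y_{r+1})=(x',P')$.

\begin{lemma}\label{graded}
The variety $Y$ is rotund.
\end{lemma}
\begin{proof}
Let $M_k\subs H_k$ be any subspaces, with $M_k=0$ for $k=0$ and $k>r$. Then
$N'_k=N_{k-1}+M_k$ is a chain, and its $k$-th field is
$F_{k-1}(x^{M_k},M_{k-1}P)^\alg$. So
\[\Psi(N')-\Psi(N)=\sum_k\td(x^{M_k},M_{k-1}P/F_{k-1})-\sum_k\dim M_k,\]
and by minimality this is non-negative.

Given $M\subs\Q^n$, let $M_k$ be the projection of $M\cap N_k$ to $H_k$. The set
$\Sigma_k$ consisting of $x'^{\,M\cap N_k}$ and $(M\cap N_{k-1})P'$ is defined
over $K'(y_1,\dots,y_k)$. Since the $y_k$ are independent,
\[\td(\Sigma_k/K',\Sigma_{k-1})\ge\td(\Sigma_k/K',y_1,\dots,y_{k-1})
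=\td(x^{M_k},M_{k-1}P/F_{k-1}).\]
Summing over $k$ gives $\td(x'^{\,M},MP'/K')\ge\sum\dim M_k=\dim M$.
\end{proof}

\subsection{Triangular form}

\begin{prop}\label{triangular}
There are subspaces $U_k\subs H_k$ with the following properties for
$1\le k\le r$, where $d_k=\dim H_k-\dim U_k$, $L_0=K$ and $L_k=F_k(U_kP)^\alg$.
\begin{enumerate}[(a)]
\item $\td(L_k/F_k)=\dim U_k$ and $\td(F_k/L_{k-1})=d_k$.
\item There is a valuation $\nu_k:F_k^\times\to\Q^{d_k}$, trivial on $L_{k-1}$,
such that $U_k$ is the kernel of $m\mapsto\nu_k(x^m)$ on $H_k$.
\end{enumerate}
In particular $\td(L_k/K)=\dim N_k$, and $L_r=K(V)^\alg$.
\end{prop}
\begin{proof}
Extend scalars to $K'(y)$ in all the vector spaces below. We have
$\Omega_{K'(y)/K'}=\bigoplus\Omega_k$, where $\Omega_k=\Omega_{K'(y_k)/K'}$. Let
$a_k:H_k\to\Omega_k$ be given by the forms $dx_i'/x_i'$, and let
$b_k:H_k\to\Omega_{k+1}$ be given by the forms $P_i'^*\omega$.

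Put $U_0=0$. We choose the $U_k$ inductively so that the map
\[D_k:U_{k-1}\oplus H_k\oplus\dots\oplus H_r\longrightarrow
\Omega_k\oplus\dots\oplus\Omega_{r+1},\]
equal to $-b_{k-1}$ on $U_{k-1}$ and to $a_i-b_i$ on $H_i$, is bijective. For
$k=1$ this holds by Lemma~\ref{graded} and Corollary~\ref{jacobian}.

Suppose that $D_k$ is bijective, with $k\le r$. Then $b_{k-1}$ is injective on
$U_{k-1}$. Put $\overline\Omega_k=\Omega_k/b_{k-1}(U_{k-1})$, of dimension $d$
say. The induced map
\[H_k\oplus\dots\oplus H_r\longrightarrow
\overline\Omega_k\oplus(\Omega_{k+1}\oplus\dots\oplus\Omega_{r+1})\]
is bijective. Let $D'$ be its second component. The first component factors
through the projection to $H_k$. So $\ker D'$ projects isomorphically onto a
subspace $T\subs H_k$, and $a_k$ maps $T$ isomorphically onto
$\overline\Omega_k$.

The map $D'$, and hence $T$, is defined over $K'(y_{k+1},\dots,y_{r+1})$, which
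is independent from $y_k$ over $K'$. We may therefore apply Lemma~\ref{residue}
to the $x_i'$ in block $k$, over
\[L=K'(y_{k+1},\dots,y_{r+1},U_{k-1}P')^\alg.\]
This field has the cardinality of the continuum, so it is isomorphic to $\C$. We
obtain a valuation whose kernel $U_k$ is complementary to $T$. Thus $d_k=d$, and
the restriction $D_{k+1}$ of $D'$ is bijective. That completes the induction.

The tuple $y_k$ has the same locus over $F_{k-1}$ as the corresponding
coordinates of $(x,P)$. So injectivity of $b_k$ on $U_k$ gives the first equality
in (a), and $\dim\overline\Omega_k=d_k$ gives the second. For (b), extend the
valuation to $L(y_k)$, restrict it to $F_{k-1}(y_k)$, transport it to the
corresponding subfield of $F_k$, and extend it to $F_k$.
\end{proof}

\section{Existential closedness}\label{closedness}

\subsection{Convergent Puiseux series}

We recall a standard construction. Let $\Lambda=\Q^h$. Each basis
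$\gamma_1,\dots,\gamma_h$ of $\Lambda$ consisting of positive elements gives a
ring $K\{t^{\gamma_1},\dots,t^{\gamma_h}\}$ of convergent power series, inside
the Hahn field $K((t^\Lambda))$. Any finite set of positive elements lies in the
$\N$-span of such a basis, so these rings form a directed family. Let $R$ be
their union, $\Pui$ its field of fractions, and $v$ the valuation.

A nonzero convergent series is a combination, with convergent coefficients, of
the finitely many monomials in its support which are minimal under divisibility.
After a change of basis, it is therefore a monomial times a unit. So $R$ is the
valuation ring of $v$. It is henselian, being a directed union of henselian local
rings. Its residue field is $K$ and its value group is divisible, so $\Pui$ is
algebraically closed.

The $h$ derivations $t^\lambda\mapsto\lambda_at^\lambda$ of $\Pui$ have constant
field $K$. For a unit $f\in R^\times$, composition defines $u(f)\in E(R)$. Taking
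$u^*\omega=dx/x$, the chain rule shows that $df/f-u(f)^*\omega$ vanishes on these
derivations.

\subsection{Solving the equations for units}

Put $\Lambda_0=0$ and $\Lambda_k=\Q^{d_k}\times\Lambda_{k-1}$, and let $\Pui_k$
be the corresponding field. Then $\Lambda_{k-1}$ is a convex subgroup of
$\Lambda_k$, and $\Pui_{k-1}\subs\Pui_k$.

\begin{prop}\label{units}
There are compatible $K$-embeddings $\iota:L_k\to\Pui_k$, for $0\le k\le r$, such
that:
\begin{enumerate}[(a)]
\item $\iota(x^{N_k})$ contains monomials $t^\lambda$ whose exponents form a
basis of $\Lambda_k$;
\item if $m\in N_k\cap\Z^n$ and $\iota(x^m)$ is a unit, then
$\iota(mP)=u(\iota(x^m))$.
\end{enumerate}
\end{prop}
\begin{proof}
Suppose that $\iota$ is defined on $L_{k-1}$. Choose
$s_1,\dots,s_{d_k}\in x^{H_k}$ whose values under $\nu_k$ form a basis of
$\Q^{d_k}$. They are a transcendence basis of $F_k$ over $L_{k-1}$. Send $s_a$ to
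$t^{(\nu_k(s_a),0)}$.

On $L_{k-1}(s)$, this identifies $\nu_k$ with the coarsening of $v$ whose value
group is $\Lambda_k/\Lambda_{k-1}$. All extensions of a valuation to an algebraic
closure are conjugate. So we can extend $\iota$ to $F_k$ in such a way that these
two valuations still correspond. This gives (a).

Let $\widetilde U_k$ be the kernel of $m\mapsto v(\iota(x^m))$ on $N_k$. Then
$\widetilde U_k\cap N_{k-1}=\widetilde U_{k-1}$. Since the values of
$\iota(x^{N_{k-1}})$ span $\Lambda_{k-1}$, the projection of $\widetilde U_k$ to
$H_k$ is $U_k$. Extend a basis of $\widetilde U_{k-1}\cap\Z^n$ to a basis of
$\widetilde U_k\cap\Z^n$ by vectors $m_1,\dots,m_e$, where $e=\dim U_k$.

We have no control over the components of the $m_i$ in $N_{k-1}$. However
$N_{k-1}P\subs E(F_k)$, by the definition of $F_k$. So
Proposition~\ref{triangular}(a) shows that $(m_1P,\dots,m_eP)$ is generic in
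$E^e$ over $F_k$, and it generates $L_k$ up to algebraic closure.

As $V$ is free, the $\iota(x_i)$ in the first $k$ blocks are multiplicatively
independent modulo $K^\times$. Apply Lemma~\ref{ax} to the units indexed by our
basis of $\widetilde U_k\cap\Z^n$ and to their images under $u$. These lie in the
field generated over $\iota(F_k)$ by the $e$ points $u(\iota(x^{m_i}))$. By (a),
the derivations have rank $\dim\Lambda_k$ on that field. So its transcendence
degree over $K$ is at least
\[\dim\widetilde U_k+\dim\Lambda_k=\dim N_k=\td(F_k/K)+e.\]
Hence the points $u(\iota(x^{m_i}))$ form a generic point of $E^e$ over
$\iota(F_k)$. Send $m_iP$ to $u(\iota(x^{m_i}))$, and extend $\iota$ to $L_k$.
Part (b) follows by additivity.
\end{proof}

\subsection{Specializing to the kernel}

\begin{proof}[Proof of Theorem~\ref{EC}]
Identify $(x,P)$ with its image under $\iota$, and put $h=\dim\Lambda_r$. After a
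change of coordinates, $v(x_1),\dots,v(x_h)$ is a basis of $\Lambda_r$ and the
other $x_i$ are units.

Since $E$ is projective, $E(\Pui_r)=E(R)$. So in a suitable ring
$K\{t_1,\dots,t_h\}$ of convergent series we can write
\[x_i=t^{a_i}f_i(t),\qquad P_i=P_i(t),\]
where $a_i\in\Z^h$, the $f_i$ are units, and the $P_i$ are analytic at $0$. The
vectors $a_1,\dots,a_h$ are linearly independent. For $i>h$ we have $a_i=0$ and
$P_i(t)=u(f_i(t))$.

For $c\in(K^\times)^h$ write $tc=(t_1c_1,\dots,t_hc_h)$, and consider the
equations
\begin{equation}\label{last}
u\big(c^{a_i}f_i(tc)\big)=P_i(tc)\qquad(i=1,\dots,h).
\end{equation}
At $t=0$ they have a non-degenerate solution, because $u$ and
$c\mapsto(c^{a_1},\dots,c^{a_h})$ are surjective and \'etale. The implicit
function theorem gives a tuple $c(t)$ of convergent units satisfying
\eqref{last}.

The substitution $t\mapsto tc(t)$ is an automorphism of $K\{t\}$. So after making
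it we still have a generic point of $V$, now of the form $x_i=t^{a_i}g_i(t)$ and
$P_i=u(g_i(t))$ for \emph{every} $i$. Evaluate at $t=(q^{k_1},\dots,q^{k_h})$,
with all the $k_a$ large integers. Then each $t^{a_i}$ lies in $\ker u$, so we
obtain points of $V\cap\Gamma^n$.

A nonzero convergent series cannot vanish at all these values of $t$, by the
identity theorem applied to one variable at a time. Since our point is generic in
$V$, its specializations are Zariski dense.
\end{proof}

\section{Complete elementary theory}\label{theory}

\subsection{Saturation over the kernel}

We treat two situations together.
\begin{enumerate}[(A)]
\item $F$ and $F'$ satisfy axiom~3 and have a common strong subspace $B$, with
the same field $k_B$ and the same restriction of $u$ to $B$. Both are
$|B|^+$-saturated.
\item $F=F'$ is an ultrapower as in Proposition~\ref{kernel}, and
$B=(C^*)^\times$. Thus $k_B=C^*$, and $B$ is strong by \eqref{plusone}. The
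structure $F$ is $\aleph_1$-saturated, and satisfies axiom~3 by Theorem~\ref{EC}.
\end{enumerate}
Let $\mathcal I$ be the set of field isomorphisms $f:k_A\to k_{A'}$ over $k_B$
such that $A\subs F$ and $A'\subs F'$ are strong subspaces of finite rank over
$B$, $f(A)=A'$, and $f$ commutes with $u$ on $A$. Because $A$ and $A'$ are
strong, these maps preserve $\Gamma$ and its complement.

A \emph{system of roots} of a tuple $x$ is a sequence of tuples $x^{1/m}$ with
$x^{1/1}=x$ and $(x^{1/mm'})^{m'}=x^{1/m}$. Suppose that systems of roots of $x$
and $x'$ are given, and that for each $m$ the map $f$ takes the locus of
$(x^{1/m},u(x^{1/m}))$ over $k_A$ to the corresponding locus for $x'$. Then $f$
extends to an isomorphism $k_{\gen{A,x}}\to k_{\gen{A',x'}}$ matching the two
systems. If both new subspaces are strong, the extension lies in $\mathcal I$.

\subsection{Generic elements}

In situation (A) we follow \cite[\S5.2]{KZ}, and obtain a generic element as a
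limit of non-generic elements whose defining systems get longer and longer.

\begin{lemma}\label{generic}
If $A$ is strong and of finite rank over $B$, then there is $g\in F^\times$ with
$d(g/A)=1$.
\end{lemma}
\begin{proof}
In situation (B), take a nonzero $\partial\in\D$ which kills a basis of $A$ over
$B$. Its constant field $C_1$ contains $k_A$. Choose $g\notin C_1$. For any
$D\ni g$ of finite rank over $A$, \eqref{submod} and \eqref{plusone} give
\[\delta(D/A)=\delta(D/D\cap C_1)+\delta(D\cap C_1/A)\ge1.\]

Now consider situation (A), and take $\omega$ over $k_0$. For each rotund
irreducible $V\subs G^n$ of dimension $n$ over $k_A$, let $V^\circ$ be the set of
smooth points where $\alpha_1\wedge\dots\wedge\alpha_n\neq0$. It is dense by
Corollary~\ref{jacobian}. Let $\varphi_V(g)$ say that there is $y$ with $y_1=g$
and $(y,u(y))\in V^\circ$.

For such a $y$ we have $\delta(y/A)\le0$. Indeed the $\alpha_i$ span the
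differentials of the locus of $(y,u(y))$ over $k_A$, and $\sum m_i\alpha_i$
vanishes on that locus whenever $y^m\in A$. Conversely, if $g\notin A$ and
$d(g/A)=0$, then $g$ extends to a basis $y$ with $\delta(y/A)=0$, and
$\varphi_V(g)$ holds for the locus $V$ of $(y,u(y))$. By saturation it is
therefore enough to find, for each $N$, some $g\notin A$ which satisfies no
$\varphi_V$ with $n\le N$.

Choose $c_0,\dots,c_N$ algebraically independent over $k_A$, and a strong
$A_1\supseteq A$ of finite rank over $A$ with all $c_i\in k_{A_1}$. Let $\xi$ be
the first affine coordinate on $E$, and let $Z\subs G$ be the curve
$x=\sum c_i\xi(P)^i$. It is rotund and free. By axiom~3 and saturation, there is
$g$ with $(g,u(g))$ generic in $Z$ over $k_{A_1}$. Then $A_2=\gen{A_1,g}$ is
strong.

Suppose that $y$ witnesses $\varphi_V(g)$, with $n\le N$, and put $D=\gen{A,y}$.
Then $\delta(D/A)\le0$, so $\td(k_D/k_A)\le N$. Let $D_i=D\cap A_i$, so that
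$D_2=\gen{D_1,g}$. We have $\delta(D/D_2)\ge0$ by \eqref{submod}, and
$\delta(D_1/A)\ge0$. Hence $\delta(g/D_1)\le0$.

It follows that the locus of $(g,u(g))$ over $k_{D_1}$ is a curve, which must be
$Z$. So $c_0,\dots,c_N\in k_{D_1}$, contradicting $\td(k_D/k_A)\le N$.
\end{proof}

\subsection{The back-and-forth argument}

\begin{prop}\label{bnf}
In either situation $\mathcal I$ is a back-and-forth system. Hence its members
are elementary maps.
\end{prop}
\begin{proof}
The identity on $k_B$ lies in $\mathcal I$. By symmetry, it suffices to extend a
given $f:k_A\to k_{A'}$ to an element $g\in F^\times\smallsetminus A$.

If $d(g/A)=1$, choose $g'$ with $d(g'/A')=1$ by Lemma~\ref{generic}. Both
$\gen{A,g}$ and $\gen{A',g'}$ are strong, and all the loci attached to their
systems of roots are equal to $G$. So $f$ extends.

Otherwise $g\in D$ for some $D$ with $\delta(D/A)=0$. We extend $f$ to $k_D$ by
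induction on the rank of $D$ over $A$. Note that an extension of a strong
subspace with $\delta=0$ is again strong.

\medskip
\paragraph{\textbf{Case 1}} Some $y\in D\smallsetminus A$ lies in $k_A$. Choose a
system of roots of $y$, and take its image under $f$ as a system of roots of
$f(y)\notin A'$. Since $A$ and $A'$ are strong, the points $u(y^{1/m})$ and
$u(f(y^{1/m}))$ are generic in $E$ over $k_A$ and $k_{A'}$ respectively. So $f$
extends to $k_{\gen{A,y}}$. As $\delta(y/A)=0$, the induction hypothesis applies.

\medskip
\paragraph{\textbf{Case 2}} There is no such $y$. Let $x$ be a basis of $D$ over
$A$, of length $n$. Choose a system of roots, and let $V_m$ be the locus of
$(x^{1/m},u(x^{1/m}))$ over $k_A$. Each $V_m$ is rotund, free and of dimension
$n$, and multiplication by $m'$ maps $V_{mm'}$ onto $V_m$.

By axiom~3 and saturation, there is a tuple $x'$ in $F'$, with a system of roots,
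such that $(x'^{1/m},u(x'^{1/m}))\in f(V_m)$ for every $m$. We may also make
$(x',u(x'))$ generic in $f(V_1)$ over any prescribed field of definition which is
small enough for the saturation. It remains to get genericity over $k_{A'}$. For
then all the loci correspond and $\delta(x'/A')=0$, so $f$ extends. In situation
(A) we can simply prescribe $k_{A'}$.

In situation (B), let $a$ be a basis of $A$ over $B$. Put $a'=f(a)$, $z=(a,x)$
and $z'=(a',x')$, and let $s$ be the length of $z$. Let $W$ be the locus of
$(z,u(z))$ over $C^*$. Then
\[\dim W-s=\delta(z/B)=\delta(a'/B).\]
Choose a countable algebraically closed $k_1\subs C^*$, containing $k_0$, such
that $W$ is defined over $k_1$ and $V_1$ is defined over $k_1(a,u(a))^\alg$.
Prescribing $k_1(a',u(a'))^\alg$ makes $(z',u(z'))$ generic in $W$ over $k_1$.

Let $M$ be spanned by the $m$ with $z'^{\,m}\in C^*$, and suppose $M\ne0$. By
\eqref{plusone}, $\td(z^M,u(z^M)/C^*)\ge\dim M+1$. This number is the dimension
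of a projection of $W$, so it equals $\td(z'^{\,M},u(z'^{\,M})/k_1)$. These last
elements are defined over $C^*$, so
\[\delta(z'/B)\le(\dim W-\dim M-1)-(s-\dim M)=\delta(a'/B)-1.\]
That contradicts the strength of $A'$, so $M=0$. Now
$\delta(z'/B)\ge\delta(a'/B)$ says that $\td(z',u(z')/C^*)\ge\dim W$. Thus
$(z',u(z'))$ is generic in $W$ over $C^*$, and $(x',u(x'))$ is generic in
$f(V_1)$ over $k_{A'}$.
\end{proof}

\subsection{Quasiminimality}

\begin{proof}[Proof of Theorem~\ref{QM}]
Let $S\subs K$ be definable over a finite set $X$. Take $C$ and $F$ from
Proposition~\ref{kernel}, and work in situation (B).

If $a,b\in K\smallsetminus C$, then $a,b\notin C^*$. By \eqref{plusone} we have
$d(a/B)=d(b/B)=1$. So some member of $\mathcal I$ sends $a$ to $b$, and by
Proposition~\ref{bnf} they have the same type over $C$. Hence either $S$ or its
complement is contained in the countable set $C$.
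\end{proof}

\subsection{Completeness and superstability}

\begin{proof}[Proof of Theorem~\ref{FO}]
The first assertion follows from Theorem~\ref{EC} and Proposition~\ref{USP}.

Axioms 1 and 3 are first-order. In any given model, axiom~2 is witnessed by
first-order sentences, one for each $V$. So the class of models of the axioms is
closed under elementary equivalence. Any two models have $\aleph_1$-saturated
elementary extensions, in which $B=\gen q$ is strong by axiom~2. These are in
situation (A), so they are elementarily equivalent by Proposition~\ref{bnf}.
Hence the models of the axioms are exactly the models of the theory of $\C_q$.

For superstability, let $\lambda\ge2^{\aleph_0}$ and work in a
$\lambda^+$-saturated model. Any set of size $\lambda$ is contained in $k_B$ for
some strong $B$ of size $\lambda$. Any $g\ne0$ lies in a strong subspace
$\gen{B,x}$ of finite rank over $B$. Choose a system of roots of $x$, and let
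$V_m$ be the associated loci over $k_B$.

By Proposition~\ref{bnf}, the type of $g$ over $k_B$ is determined by the
sequence $(V_m)$ together with an expression for $g$ as an element of $B$ times a
monomial in the roots. There are at most $\lambda$ such expressions, and at most
$\lambda$ choices of $V_1$. Each $V_m$ is one of the finitely many components of
the preimage of $V_1$ under multiplication by $m$. So there are at most
$\lambda\cdot2^{\aleph_0}=\lambda$ types, and the theory is superstable.
\end{proof}

\section{Corollaries and final comments}\label{comments}

\begin{cor}
\begin{enumerate}[(1)]
\item For every complex $q$, the real line is not definable in
$(\C;+,\cdot,X_q)$. For every $q\in\C_p$ with $0<|q|<1$, neither $\Q_p$ nor the
valuation ring is definable in $(\C_p;+,\cdot,X_q)$.
\item For all but countably many complex $q$, the structure $(\C;+,\cdot,X_q)$ is
superstable, and so does not interpret the ring $\Z$.
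\item For the same $q$, if $q,x_1,\dots,x_n\in\C^\times$ are multiplicatively
independent, then in the model of section~\ref{axioms} we have
$\td(x,u(x)/\Q(q,j))\ge n$.
\end{enumerate}
\end{cor}
\begin{proof}
The function $X_q$ is definable with parameters in $K_q$. The sets in (1) are
uncountable and have uncountable complements, so Theorem~\ref{QM} applies. Part
(2) follows from Theorem~\ref{FO}, and part (3) from axiom~2.
\end{proof}

Part (2) contrasts with $\exp$, where the ring $\Z$ is definable as the
stabilizer of the kernel, so that stability can only hold relative to arithmetic
as in \cite{KZ}.

We have not identified the countable set excluded in Theorem~\ref{FO}, and we
give no effective bounds in axiom~2. We also make no claim of uncountable
categoricity, which would require an analysis of models with standard kernel.
Finally, the proof of Theorem~\ref{EC} relies on the completeness of $E$ and on
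the fact that the kernel accumulates at $0$. It does not settle the corresponding
conjecture for $\exp$.

\end{document}
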